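\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P_g}
\newcommand{\EE}{\mathbb E_g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\fl}{\mathsf a}
\newcommand{\ep}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Tracy--Widom fluctuations for the spectral gap\\ of Weil--Petersson random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
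\maketitle

\begin{abstract}
We prove that for a Weil--Petersson random closed hyperbolic surface of genus $g$, the variable $(\pi^2g)^{2/3}(\frac14-\lambda_1)$ converges in law to the GOE Tracy--Widom distribution. The bound $\lambda_1\ge\frac14-O(g^{-c})$ of Hide, Macera and Thomas therefore holds for every $c<\frac23$, and the exponent $\frac23$ is optimal. Moreover, about $83\%$ of surfaces of large genus have $\lambda_1>\frac14$.

We resample the surface by Fenchel--Nielsen twists along long random simple closed geodesics. This gives a local law and loop equations for the resolvent, and a theorem of Bourgade and Huang identifies the limit.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $X$ be a closed connected hyperbolic surface of genus $g$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$. The spectrum of the hyperbolic plane $\HH$ begins at $\frac14$, and $\lambda_1\le\frac14+o(1)$ as $g\to\infty$ by Huber's theorem. We determine how $\lambda_1$ is distributed around $\frac14$ when $X$ is drawn from the Weil--Petersson probability measure $\PP$ on the moduli space $\mathcal M_g$.

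Let $F_1$ be the Tracy--Widom distribution function with $\beta=1$ \cite{TW}. It is the law of the largest point of the $\mathrm{Airy}_1$ point process.

\begin{thm}\label{main}
For every fixed $k$, the vector $\big((\pi^2g)^{2/3}(\frac14-\lambda_j)\big)_{1\le j\le k}$ converges in distribution, as $g\to\infty$, to the $k$ largest points of the $\mathrm{Airy}_1$ point process. In particular, for every $t\in\mathbb R$,
\[
\lim_{g\to\infty}\PP\Big[\lambda_1\ge\frac14-\frac{t}{(\pi^2g)^{2/3}}\Big]=F_1(t).
\]
\end{thm}

Hide, Macera and Thomas \cite[Theorem 1.1]{HMT} proved that $\lambda_1\ge\frac14-O(g^{-c})$ with probability tending to $1$, for an unspecified $c>0$. Since $F_1$ is continuous and $F_1<1$, Theorem \ref{main} gives the sharp form of their result.

\begin{cor}\label{cor}
The bound $\lambda_1\ge\frac14-A_g\,g^{-2/3}$ holds with probability tending to $1$ if and only if $A_g\to\infty$. Moreover $\PP[\lambda_1>\frac14]\to F_1(0)\approx0.83$. In particular, every sufficiently large genus contains a closed hyperbolic surface with $\lambda_1>\frac14$.
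\end{cor}

\begin{rem}
The theorem of \cite{HMT} is an input to our proof: it excludes eigenvalues at distance more than $g^{-c}$ below $\frac14$. We do not compute a genus beyond which the last assertion of Corollary \ref{cor} holds.
\end{rem}

\subsubsection*{Motivation}

Selberg conjectured that congruence surfaces have no nonzero eigenvalue below $\frac14$. Problem 1.3 of \cite{HMT} asks whether there are closed surfaces of arbitrarily large genus with this property. The same paper conjectures Tracy--Widom fluctuations on the scale $\mathrm{Vol}(X)^{-2/3}$, in line with the random matrix predictions for chaotic systems with time reversal symmetry. Theorem \ref{main} proves this conjecture for the Weil--Petersson model, and Corollary \ref{cor} answers the problem.

\subsection{Related work}

\subsubsection*{Random hyperbolic surfaces}

Mirzakhani \cite{Mir13} proved a uniform spectral gap for the Weil--Petersson model. Wu and Xue \cite{WX} and Lipnowski and Wright \cite{LW} obtained $\frac3{16}-\ep$, and Anantharaman and Monk \cite{AM} obtained $\frac14-\ep$. The polynomial rate of \cite{HMT} was recently extended to surfaces with $o(\sqrt g)$ cusps, again with an unspecified exponent \cite{HHMTWZ}; see also \cite{GH}. For random covers, near optimal gaps are due to Hide and Magee \cite{HM} and to Magee, Puder and van Handel \cite{MPvH}. Rudnick \cite{Rud} found the GOE variance for smooth statistics in the bulk.

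\subsubsection*{Random graphs and loop equations}

The analogue of Theorem \ref{main} for random regular graphs is due to Huang, McKenzie and Yau \cite{HMY}. It rests on the local resampling method of \cite{BHY,HY}. We take from these works the overall plan: resample the neighbourhood of a point, deduce a local law, and then extract loop equations from the second order terms. The induction on scales in \S\ref{sec:apriori} follows an idea of \cite{BKY}, and the moment bound of Lemma \ref{moments} follows Bourgade, Mody and Pain \cite{BMP}. The passage from loop equations to the $\mathrm{Airy}_1$ process is a theorem of Bourgade and Huang \cite{BH}.

\subsection{Overview of the proof}

\subsubsection*{Resampling by twists}

We replace edge switchings by Fenchel--Nielsen twists, which preserve the Weil--Petersson measure. A random closed geodesic $\alpha$ of length $(\log g)^4$ is equidistributed and usually has a wide embedded collar. Twisting along it by $(\log g)^2$ moves the two half-planes adjacent to a point of $\alpha$ to independent random places on the surface.

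To observe a half-plane we use a \emph{one-sided source}, a function whose image under the resolvent of $\HH$ is supported in that half-plane. Take two such sources on opposite sides of $\alpha$. The corresponding entry of the resolvent $G=(\Delta-z)^{-1}$ changes only to second order under the twist. It is therefore no larger than an entry between independent points. Point sources decompose into one-sided ones, and this gives a local law.

\subsubsection*{The loop equation}

Let $N$ be the area of $X$, and let $w(z)$ be the mean of $G-G_\HH$ on the diagonal. The mean of the above entry is a multiple of $\sqrt{\frac14-z}\,w$ before the twist, and is $O(1/N)$ after it. The second order term accounts for the difference, and we can compute its mean because the two half-planes have become independent. The result is, informally,
\[
\EE\Big[w^2-\frac\pi2\sqrt{\tfrac14-z}\;w+\frac1{N^2}\Tr G^2\Big]\approx0 .
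\]
This is the first loop equation of the GOE at its edge. Theorem \ref{loop} gives the whole hierarchy with a power saving.

\subsection*{Organisation of the paper}

Section \ref{sec:geo} contains the geometric estimates, and Section \ref{sec:res} proves the loop equation. Section \ref{sec:proof} proves Theorem \ref{main}, using Propositions \ref{meansq} and \ref{supnorm} as black boxes. These are proved in Section \ref{sec:resample}.

\subsection*{Notation}

Throughout, $g$ is large and
\[
N=4\pi(g-1),\quad L=\log g,\quad R=L/100,\quad T_0=L^{3/2},\quad T=L^2,\quad \ell=L^4 .
\]
Constants $C$ may change from line to line and may depend on parameters that are fixed as $g\to\infty$. We write $A\lesssim A'$ or $A=\tO(A')$ if $|A|\le g^{o(1)}A'$, uniformly in all other variables. A quantity is \emph{negligible} if it is $O(g^{-n})$ for every $n$.

\section{Geometric estimates}\label{sec:geo}

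\subsection{Background}

Put $W_m=(4\pi^2)^m(m-1)!/\sqrt m$. By \cite[Lemma 3.2]{Mir13} and \cite[Theorem 1.2]{MZ}, Weil--Petersson volumes satisfy
\begin{equation}\label{vol}
V_{h,n}(x_1,\dots,x_n)\le CW_{2h-2+n}\,e^{\sum x_i/2},\qquad V_g\ge C^{-1}W_{2g-2}.
\end{equation}

We identify $\mathrm{PSL}_2(\mathbb R)$ with $T^1\HH$, with base point $o\in\HH$. Right multiplication by $\fl_t=\mathrm{diag}(e^{t/2},e^{-t/2})$ is the geodesic flow. The oriented geodesic $\{\fl_to\}$ is the \emph{axis}. Elements $v$ of $M=T^1X$ are called \emph{frames}, and $\av\cdot$ is the mean over $v$ for the Liouville probability measure. A frame determines a covering map $\pi_v:\HH\to X$ with deck group $\Gamma=\Gamma_v$.

Call $X$ \emph{regular} if $\sys(X)\ge L^{-1/2}$ and $\lambda_1\ge\lambda_*/2$, where $\lambda_*\in(0,\frac14)$ is the absolute constant of Lemma \ref{good}. By the decay of matrix coefficients \cite{Rat,Mat}, there is an absolute $c_0>0$ such that, for regular $X$ and $h\in\mathrm{PSL}_2(\mathbb R)$,
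\begin{equation}\label{mix}
|\av{\xi(v)\xi'(vh)}-\av\xi\av{\xi'}|\le Ce^{-c_0d(o,ho)}\|\xi\|_{H^3(M)}\|\xi'\|_{H^3(M)} .
\end{equation}
Applying this to bump functions and integrating over $h$ gives
\begin{equation}\label{count}
\#\{\gamma\in\Gamma:d(x,\gamma y)\le t\}\lesssim e^t(e^{-c_0t}+N^{-1}).
\end{equation}
We fix the constants
\[
B=\max(50,100/c_0),\qquad \rho_0=R/B^5=:c_2L .
\]

\subsection{Good surfaces}

Let $\cG\subset\mathcal M_g$ be the set of surfaces with $\sys(X)\ge L^{-1/2}$ on which, at every point, the loops of length at most $R$ generate a cyclic group. On $\cG$,
\begin{equation}\label{short}
\#\{\gamma:d(x,\gamma y)\le R/2\}\lesssim1 .
\end{equation}
A statement holds \emph{with overwhelming probability} (w.o.p.) if it holds on $\cG$ outside a set of negligible probability. By a diagonal argument, ``w.o.p.\ $A\lesssim A'$'' is equivalent to ``for each $\ep>0$, w.o.p.\ $|A|\le g^\ep A'$''.

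\begin{lem}\label{good}
We have $\PP(\cG)\to1$. There is an absolute $\lambda_*>0$ such that w.o.p.\ $\lambda_1\ge\lambda_*$ and
\begin{equation}\label{loops}
\int_X\#\{\gamma\ne1:d(x,\gamma x)\le t\}\,dx\lesssim e^t\qquad(t\le20\ell).
\end{equation}
\end{lem}

\begin{proof}
Mirzakhani proved that $\PP[\sys\le\ep]\le C\ep^2$ \cite[Theorem 4.2]{Mir13}. Monk and Thomas \cite{MT} proved that, with probability tending to $1$, all loops of length less than $L/4$ at any one point are powers of a single loop. Hence $\PP(\cG)\to1$.

By Cheeger's inequality and \cite[Proposition 4.7]{Mir13}, $\lambda_1\ge\lambda_*$ unless, for some $m\le g-1$, a simple multicurve of length at most $m/4$ cuts $X$ into two connected pieces, one of Euler characteristic $-m$. By Mirzakhani's integration formula \cite{Mir07} and \eqref{vol}, the expected number of these is at most
\[
C\frac{W_mW_{2g-2-m}}{W_{2g-2}}e^{m/4}\sum_n\frac{(m/4)^{2n}}{(2n)!}\le Ce^{m/2}\binom{2g-2}m^{-1}.
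\]
The sum over $m\ge m_0$ is $O(g^{-m_0/2})$. If $m<m_0$, the $1$-neighbourhood of the piece has bounded area. On $\cG$ the piece is then covered by $O(L^{1/2})$ balls of radius $2$, so its fundamental group lies in the group generated by the loops of length $O(L^{1/2})$ at one point. This is impossible on $\cG$. As $m_0$ is arbitrary, the bound on $\lambda_1$ follows.

Let $n(t)$ be the maximum over $t'\le t$ of $e^{-t'}$ times the number of closed geodesics of length at most $t'$. A closed geodesic of length $t'\le t$ contributes $\lesssim e^{(t-t')/2}$ to \eqref{loops}. So the left side of \eqref{loops} is $\lesssim n(t)e^t$, and we must show $n(t)\lesssim1$.

By \eqref{count}, a closed geodesic of length at most $t$ meets $\lesssim e^t$ others of length at most $t$. If there are $g^\ep e^t$ simple ones, there are therefore at least $(g^\ep e^t/2)^k$ ordered disjoint $k$-tuples of them. By the integration formula and \eqref{vol}, the expected number of such tuples is at most $C_k(t^2e^t)^k$. Markov's inequality shows that w.o.p.\ the simple ones number $\lesssim e^t$, for all integers $t\le20\ell$.

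On $\cG$, closed geodesics of length at most $R$ are iterates of simple ones, so $n(R)\lesssim1$. A non-simple closed geodesic of length in $[t-1,t]$ is a product of two nontrivial loops at one point, the shorter of length at most $t/2$. Count the shorter loop by integrating over its base point, and the longer by \eqref{count}. For $t\ge R$, there are then $\lesssim n(\frac t2+3)\,e^t(e^{-c_0R/2}+N^{-1})$ such geodesics. The last factor is a negative power of $g$, and induction on $t$ finishes the proof.
\end{proof}

We call $X\in\cG$ \emph{good} if it satisfies the conclusions of Lemma \ref{good}. For good $X$ and $x,y\in\HH$ with $d(x,y),t\le10\ell$,
\begin{equation}\label{return}
\av{\#\{\gamma\in\Gamma_v\setminus\{1\}:d(x,\gamma y)\le t\}}\lesssim e^{2t}/N .
\end{equation}
Indeed, put $d=d(x,y)$. A uniform point on the circle of radius $d$ about $x$ lies within $t$ of $\gamma^{-1}x$ with probability at most $Ce^{t-d}$, and only if $d(x,\gamma x)\le d+t$. Now apply \eqref{loops}.

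\subsection{Long closed geodesics}

Consider pairs $(\alpha,p)$, where $\alpha$ is an oriented closed geodesic of length $\ell_\alpha\in[\ell,\ell+1]$ and $p$ is a frame tangent to $\alpha$. Let $\mu_X$ be the measure on such pairs given by $e^{-\ell_\alpha}$ times arc length on each periodic orbit. Call $\Xi:M^4\to\mathbb C$ \emph{tame} if its supremum and Lipschitz constant are at most $e^{O(T_0)}$.

\begin{lem}\label{equi}
Let $X$ be regular, $\Xi$ tame, and $t_1,\dots,t_4$ contained in an interval of length $3\ell/4$. The following hold up to negligible errors.
\begin{enumerate}
\item For every interval $I\subset[\ell,\ell+1]$,
\[
\int_{\ell_\alpha\in I}\Xi(p\fl_{t_1},\dots,p\fl_{t_4})\,d\mu_X=|I|\,\av{\Xi(v\fl_{t_1},\dots,v\fl_{t_4})}.
\]
\item If a gap of length $T/4$ splits the times into two groups, the last mean is unchanged when $v$ is replaced by an independent frame in one group.
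\end{enumerate}
\end{lem}

\begin{proof}
(1) This is Margulis's argument \cite{Mar}. By flow invariance assume $|t_i|\le\tau:=3\ell/8$. Let $n(x)$ and $\bar n(y)$ be the upper and lower unipotent matrices. Put $\ep=e^{-T}$ and
\[
\cB=\{n(x)\bar n(y)\fl_t:|x|,|y|\le\ep e^{-\tau},\ |t|\le\ep\}.
\]
The integrand varies negligibly on each $v\cB$. It thus suffices to show that $\mu_X(v\cB,\ \ell_\alpha\in I)$ is $|I|+O(\ep)$ times the Liouville measure of $v\cB$, and then to average over $v$.

Passages through $v\cB$ correspond to elements $\gamma=h\fl_th^{-1}\in\Gamma_v$ with $h=n(x)\bar n(y)\in\cB$ and $t\in I$. Each has weight $2\ep e^{-t}$. Multiplying matrices gives $\gamma=\bar n(y')\fl_{t'}n(x')$ with $(x',y',t')=(-x,y,t)+O(e^{-2\tau})$. Up to a perturbation of the boundary, we are therefore counting $\gamma$ with
\[
\fl_{-\tau}\gamma\fl_{-\tau}\in\{\bar n(y)\fl_{t-2\tau}n(x):|x|,|y|\le\ep,\ t\in I\}.
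\]
Multiplying on either side by elements $\ep^2$-close to the identity changes these coordinates by $O(\ep^2)$. So \eqref{mix}, applied to mollifiers of that size as in \cite{EM}, evaluates the count by Haar measure with error $\ep^{-C}e^{-c_0\ell/4}$ relative to the case $|I|=1$. Haar measure is $e^{t-2\tau}dx\,dy\,dt$. The total weight is thus $(|I|+O(\ep))\,8\ep^3e^{-2\tau}/\mathrm{vol}(M)$, as required.

(2) A partition of unity at scale $e^{-L^{1.6}}$ reduces us to a product $\xi(v)\xi'(v\fl_t)$ with $t\ge T/4$, where $\xi$ depends on times $\le0$ and $\xi'$ on times $\ge0$. Then $\xi$ is $e^{O(L^{1.6})}$-Lipschitz in the unstable and flow directions, and $\xi'$ in the stable and flow directions. Mollify $\xi$ at scale $\ep=e^{-L^{1.8}}$. The cost is negligible in the unstable and flow directions. In the stable direction we transfer the averaging to $\xi'$ by invariance of the measure, and the cost is again negligible. Mollify $\xi'$ in the same way at scale $\ep^2$, and apply \eqref{mix}.
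\end{proof}

We apply Lemma \ref{equi} to indicator functions through Lipschitz majorants and minorants.

A tuple $(\alpha_i,p_i)_{i\le k}$ is \emph{$\rho$-wide} if the $\alpha_i$ are simple and their $\rho$-neighbourhoods are disjoint embedded collars. A point $x\in\HH$ is \emph{screened} at $p_i$ if, in the cover $\pi_{p_i}$, the perpendicular from $x$ to the axis comes within distance $4$ of another lift of $\bigcup_j\alpha_j$. A \emph{flow box} is a set $v\{n(x)\bar n(y)\fl_t:|x|,|y|,|t|\le\ep_0\}$, with $\ep_0$ a small absolute constant, at a place where the injectivity radius exceeds $1$.

\begin{lem}\label{avoid}
Let $X$ be good.
\begin{enumerate}
\item Each of the following events has $\mu_X$-measure at most $g^{-0.9}$: $\alpha$ is not $R$-wide; $\alpha$ comes within $2R$ of a given curve of length at most $2\ell$; a given $x\in B(o,2T_0)$ is screened at $p$ by $\alpha$.
\item A flow box has $\mu_X$-measure $\asymp1/N$. Condition $\mu_X$ on a flow box. Let $x\in X$, and let $0,t,t'$ lie in an interval of length $3\ell/4$, with $|t|\le|t'|$. Then
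\begin{align*}
\mathbb P[d(p\fl_t,x)\le\rho]&\lesssim e^{2\rho}(e^{-c_0|t|}+N^{-1}),\\
\mathbb P[d(p\fl_t,p\fl_{t'})\le\rho]&\lesssim e^{2\rho}(e^{-c_0|t-t'|/2}+N^{-1}).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{equi}(1) we may work with the Liouville measure. For (1), sum over pairs of points in unit-spaced nets on the curves involved. By \eqref{return}, or by comparing areas for the second event, each pair contributes $\lesssim e^{4R}/N$.

For (2), let $t>0$; negative times are symmetric. An unstable arc of length $\asymp1$ flows to a horocyclic arc of length $\asymp e^t$ inside a ball of radius $t+C$. Each lift of $x$ is $\rho$-close to a part of length at most $Ce^\rho$, and \eqref{count} bounds the number of relevant lifts. This proves the first bound. For the second, let $t'>0$ and $t_+=\max(t,0)$. Cut the unstable arcs of the box into pieces of length $\asymp e^{-t_+}$. On each piece $p\fl_t$ moves by $O(1)$. Apply the first argument for the time $t'-t_+\ge|t-t'|/2$.
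\end{proof}

\subsection{Twisting}

Given a wide tuple, cut $X$ along the $\alpha_i$ and reglue with a shift by $T$, with a fixed choice of sign. Call the result $X'$. The left copy of $p_i$ becomes a frame $p_i'$ of $X'$, and the right copy becomes $p_i'\fl_{\pm T}$. Primes will indicate quantities on $X'$.

\begin{lem}\label{twist}
The twist preserves the measure $\PP(dX)\,\mu_X^{\otimes k}$ on $\rho$-wide tuples. If $\rho\ge R$, then $X'\in\cG$ if and only if $X\in\cG$. If $X$ is good and $\rho\to\infty$, then $X'$ is regular.
\end{lem}

\begin{proof}
For each topological type of tuple, unfold the integral as in \cite{Mir07}. By Wolpert's formula \cite{Wol}, given the cut surface, the positions of the left and right copies of the $p_i$ on its boundary have Lebesgue measure. The twist translates the latter. It preserves the lengths $\ell_{\alpha_i}$ and the width of the collars.

Essential loops of length at most $\min(\rho,R)$ cannot meet the $\alpha_i$, on either surface. This gives the claims about $\cG$ and the systole.

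Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in the collars, $\chi_2=0$ near the $\alpha_i$, and $|\nabla\chi_i|\le C/\rho$. For $f$ on $X'$ with $\int\chi_2f=0$, regard $\chi_1f$ as a function on hyperbolic cylinders and $\chi_2f$ as a function on $X$. Then
\[
\|\nabla f\|^2\ge\tfrac14\|\chi_1f\|^2+\lambda_*\|\chi_2f\|^2-C\rho^{-2}\|f\|^2 .
\]
The min-max principle gives $\lambda_1(X')\ge\lambda_*/2$.
\end{proof}

We use the invariance in the following way. Suppose that for each $X$ in an event $\mathcal E$, a set of wide tuples of $\mu_X^{\otimes k}$-measure at least $m_1$ is twisted into a fixed set $\mathcal E'$. Suppose also that the fibre of $\mathcal E'$ over each $X'$ has $\mu_{X'}^{\otimes k}$-measure at most $m_2$. Then
\begin{equation}\label{compare}
\PP(\mathcal E)\le m_2/m_1 .
\end{equation}

\section{The loop equation}\label{sec:res}

\subsection{The resolvent}

Write $z=\frac14-u^2$, $s=\frac12+u$ and $\eta=|\im z|$. We always assume
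\[
0<\re u\le\tfrac12+\ell^{-1},\qquad|\im u|\le\tfrac12,\qquad\eta\ge1/g .
\]
Let $G=(\Delta-z)^{-1}$ on $X$, let $G_\HH$ be the resolvent kernel of $\HH$, and let $\varphi=\varphi_z$ be the spherical function. At distance $d\ge1$ we have $|G_\HH|\le Ce^{-d\re s}$ and $|\varphi|\le Cd\,e^{-d(1-\re s)}$. Put
\[
w=\frac1N\int_X(G-G_\HH)(x,x)\,dx,\qquad m_\HH=-\frac{\digamma(s)}{2\pi},\qquad m=m_\HH+w,\qquad\nu=\tfrac12\tan\pi u,
\]
where $\digamma$ is the digamma function. Up to a constant, $m_\HH$ is the regular part of $G_\HH$ on the diagonal. Hence, up to a real constant depending on $X$,
\[
m(z)=\frac1N\sum_{j\ge0}\Big(\frac1{\lambda_j-z}-\frac1{\lambda_j+1}\Big).
\]
For small $u$, the kernel $G_\HH$ continues analytically in $u$, and
\begin{equation}\label{jump}
G_\HH|_{-u}=G_\HH|_u+\nu\varphi,\qquad m_\HH(z)=m_\HH(\tfrac14)-\tfrac\pi4u+O(|u|^2).
\end{equation}

To remove the singularity on the diagonal, fix a smooth radial bump of radius $\frac1{10}$. Let $\omega$ be its multiple with Selberg transform $\hat\omega(z)=1$, so that convolution with $\omega$ fixes solutions of $(\Delta-z)f=0$. Put $K=\omega G$ and $K_\HH=\omega G_\HH$. These kernels are smooth and symmetric. The difference $G-K$ is the periodisation of a square integrable kernel of range $\frac1{10}$. For $x,y\in\HH$ define
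\[
\Phi_v(x,y)=K(\pi_vx,\pi_vy)-K_\HH(x,y).
\]
We extend kernels bilinearly to finite measures, and write $\|\psi\|_1$ for total variation. Our control parameters are
\begin{align*}
\Lambda&=\sup_{x,y}\Big|K(x,y)-\sum_{d(x,\gamma y)\le\rho_0}K_\HH(x,\gamma y)\Big|,&
D&=\sup_{x,y\in\HH}\av{|\Phi_v(x,y)|^2}^{1/2},\\
\Theta^2&=\frac1N\Big(1+\sup_x\|K(x,\cdot)\|_2^2\Big),&
\bar\Theta&=\frac1N\|K\|_{\mathrm{HS}} .
\end{align*}
On $\cG$ these quantities and $w$ are bounded by a power of $g$, and so are their Lipschitz constants in $z$. Estimates that hold w.o.p.\ uniformly for each $z$ therefore hold for all $z$ at once. Also
\begin{equation}\label{ward}
\bar\Theta^2\le\frac C{N^2}\sum_j\frac1{|\lambda_j-z|^2}=\frac{C|\im m|}{N\eta}\lesssim\Theta^2 .
\end{equation}
On a regular surface, expanding $K$ in eigenfunctions and using \eqref{mix} gives
\begin{equation}\label{far}
\av{|\Phi_v(x,y)|^2}\le2\Theta^2\qquad\text{if }d(x,y)\ge T_0 .
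\end{equation}

\begin{lem}\label{basic}
Let $X$ be good and $d(x,y)\le10\ell$. Then
\begin{equation}\label{mean}
\av{\Phi_v(x,y)}=w\,\varphi(x,y)+\tO(1/N).
\end{equation}
If $\Lambda\le1$, then $\sup|K|\lesssim1$ and $\Theta^2\lesssim1/(N\eta)$. In that case $|\Phi_v(x,y)|\lesssim\Lambda+g^{-c_2/2}$ outside a set of frames of measure $g^{-0.9}$.
\end{lem}

\begin{proof}
The mean of $G(\pi_vx,\pi_vy)-G_\HH(x,y)$ is a radial function $f$ with $f(0)=w$. It satisfies $(\Delta-z)f=\varrho$, where $\varrho$ is the mean of $\sum_{\gamma\ne1}\delta_{\gamma x}$. Variation of constants gives
\[
f(d)=w\varphi(d)+\int_{t\le d}\big(\varphi(t)G_\HH(d)-\varphi(d)G_\HH(t)\big)\varrho(dt).
\]
The integrand is $\lesssim e^{-t}$ on the support of $\varrho$, so the integral is $\lesssim1/N$ by \eqref{loops}. Convolving with $\omega$ proves \eqref{mean}. The bounds on $K$ and $\Phi$ follow from \eqref{short} and \eqref{return}. The bound on $\Theta$ follows from $\eta\|G\psi\|_2^2=|\im\int\bar\psi\,G\psi|$, with $\psi=\omega(x,\cdot)$.
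\end{proof}

\subsection{The effect of a twist}

For a wide tuple, let $U$ and $U^+$ be the unions of the collars of width $2$ and $3$. We identify $X\setminus U$ with $X'\setminus U$.

\begin{lem}\label{tmatrix}
Fix $c>0$ and $k$. Let $X$ be good with $\Lambda\le g^{-c}$, and twist along a $\rho$-wide $k$-tuple with $\rho\ge cL$.
\begin{enumerate}
\item There is a kernel $\cT$ on $U\times U$ with $|\cT|\lesssim1$ such that
\[
K'(x,y)=K(x,y)-\iint K(x,q)\cT(q,q')K(q',y)\,dq\,dq'\qquad(x,y\notin U^+).
\]
If $k=1$ and $\rho\ge\rho_0$, then $\cT$ is within $\tO(\Lambda+g^{-c_2/2})$ of the periodisation of $\cT_\HH$, the corresponding kernel for the twist of $\HH$ along the axis.
\item $\sup|K'|\lesssim1$, $\ \Theta'\lesssim\Theta$, $\ \bar\Theta'\lesssim\bar\Theta+\Theta^2$ and $D'\lesssim D+\Theta$.
\item If $\psi$ is supported off $U^+$ and $y\notin U^+$, then
\begin{align*}
|K\psi(y)|&\lesssim|K'\psi(y)|+\|K'\psi\|_{L^1(U)},\\
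\|K\psi\|_2&\lesssim\|K'\psi\|_2+\sqrt N\,\Theta\,\|K'\psi\|_{L^1(U)} .
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
In Fermi coordinates $(h,\sigma)$, realise the twist by a shear $(h,\sigma)\mapsto(h,\sigma\pm T\chi(h))$, with $\chi$ going from $0$ to $1$ inside $|h|<1$. The shear preserves area and has distortion $\lesssim1$. Thus $\Delta'=\Delta+\mathsf B$, where $\mathsf B$ is a symmetric form of norm $\lesssim1$ on $\mathcal H=H^1(\{|h|<1\})$.

Let $G_{\mathcal C}$ be the resolvent of the disjoint union of the cylinder covers of the $\alpha_i$. Its twisted version $G'_{\mathcal C}$ is its conjugate by the shear. The kernel $G_{\mathcal C}$ decays like $e^{-d/2}$ along the collars. By Schur's test and elliptic estimates, both operators have norm $\lesssim1$ from $\mathcal H^*$ to $\mathcal H$. So $\mathsf T_{\mathcal C}=\mathsf B-\mathsf BG'_{\mathcal C}\mathsf B$ has norm $\lesssim1$, and it satisfies $\mathsf T_{\mathcal C}=\mathsf B-\mathsf BG_{\mathcal C}\mathsf T_{\mathcal C}$.

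On $U^+\times U^+$, the kernel $\mathsf E=G-G_{\mathcal C}=K-K_{\mathcal C}$ solves $(\Delta-z)\mathsf E=0$ in each variable. A geodesic arc between points of $U^+$ that leaves the wide collars has length at least $2\rho-6$. So \eqref{short} gives $|\mathsf E|\lesssim\Lambda+e^{-\rho}+e^{-\rho_0/2}$. By interior estimates the same bound holds for $\|\mathsf E\|_{\mathcal H^*\to\mathcal H}$.

We can therefore define $\mathsf T=\mathsf T_{\mathcal C}(1+\mathsf E\mathsf T_{\mathcal C})^{-1}$ by a Neumann series. It satisfies $\mathsf T=\mathsf B-\mathsf BG\mathsf T$, whence
\begin{equation}\label{GTG}
G'=G-G\mathsf TG .
\end{equation}
For $x\notin U^+$, the function $G(x,\cdot)=K(x,\cdot)$ is a solution on $U$, and so is fixed by $\omega$. This proves (1) with $\cT=\omega\mathsf T\omega$.

Elliptic estimates and duality give $\|G\|_{\mathcal H^*\to L^2(X)}\lesssim\sqrt N\Theta$. They also bound by $\tO(1)$ the norm of $G$ from $\mathcal H^*$ to $L^2$ of any set of area $\lesssim1$. Apply \eqref{GTG} to the bump $\omega(x,\cdot)$ of $X'$, and use elliptic regularity on $X'$. This bounds $\sup|K'|$ and $\Theta'$. The bound on $\bar\Theta'$ follows from (1) off $U^+$ and from $\Theta'$ on $U^+$.

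By \eqref{far}, for $D'$ we need only consider $d(x,y)\le T_0$. The frames for which the segment $[x,y]$ meets $U^+$ have measure $\lesssim1/N\le\Theta^2$. The others are also frames of $X$, with the same segment. For these, (1) gives $|\Phi'-\Phi|\lesssim\|K(\pi_vx,\cdot)\|_{L^1(U)}$, whose mean square is $\lesssim\Theta^2$.

Finally, (3) follows from $G=G'+G\mathsf BG'$ applied to $\omega\psi$, since $K'\psi$ is a solution on $U$.
\end{proof}

The kernel $\cT_\HH=\omega(\mathsf B-\mathsf BG'_\HH\mathsf B)\omega$ is symmetric and lives on the strip $|h|\le2$. It is analytic in $u$ for $|u|<\frac1{10}$, where
\begin{equation}\label{Tdecay}
|\cT_\HH(q,q')|\lesssim\exp\big(-\tfrac13(|\sigma(q)-\sigma(q')|-T)_+\big).
\end{equation}

\subsection{One-sided sources}\label{sec:sources}

A \emph{left source} is a measure $\psi$ on $B(o,2T_0)$ with $\|\psi\|_1\le C$ that has the following two properties. It is supported at distance at least $5$ to the left of the axis. Moreover $|K_\HH\psi|\le e^{-T_0/3}$ to the right of the axis and within distance $4$ of it. \emph{Right sources} are defined symmetrically. We obtain sources as $(\Delta-z)W$ with $W$ supported on one side, by discarding a tail of mass $O(e^{-T_0/2})$. The truncation causes only negligible errors, and we do not mention it again.

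Place a left source at the left copy of a frame of $\alpha_i$, and a right source at the right copy of a frame of $\alpha_i$. Unscreened points have the same image in $X$ and in $X'$. So Lemma \ref{tmatrix}(1) applies to the two sources, with an error $\lesssim$ their screened mass.

\subsubsection*{A model pair}

In the upper half-plane, with the imaginary axis as the axis, put
\[
\psi_\pm=(\Delta-z)\big(y^sf(\pm x)\chi(y)\big).
\]
Here $f\ge0$ is a fixed bump on $[1,2]$, and $\chi$ equals $1$ near $0$ and vanishes for $y\ge10^{-3}$. These are a right and a left source. As $y,y'\to0$ we have $\varphi\sim\mathbf c(u)(yy'/|x-x'|^2)^{1-s}$, where the Harish-Chandra function $\mathbf c$ has a simple pole at $0$ and no zeros in $\re u\ge0$. Green's formula in each variable gives
\begin{equation}\label{kappa}
\varkappa:=\varphi(\psi_-,\psi_+)=4u^2\mathbf c(u)\iint f(x)f(x')(x+x')^{2u-1}dx\,dx',\qquad|\varkappa|\asymp|u| .
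\end{equation}
There is no cancellation in the integral, because the phase varies by at most $\log2$.

\subsubsection*{Decomposing a point source}

Let $Y$ be $\HH$ with $h$ the distance to a point, or a hyperbolic cylinder with $h$ the distance to the core. Let $r$ be so large that the circles $\{h=r\}$ are long, and let $h(x)\le r/2$. Suppose $W=G_Y(x,\cdot)$ satisfies $|W|\le Ae^{-(h-r)/2}$ for $h\ge r-2$.

Let $\chi(h)$ go from $0$ to $1$ on $[r,r+1]$. Let $\chi_i$ be a partition of unity in the angular variable, adapted to arcs of length $\asymp1$ on $\{h=r\}$. Put $V=(1-\chi)W$ and $\psi_i=(\Delta-z)(\chi\chi_iW)$. Then
\begin{equation}\label{decomp}
\delta_x=(\Delta-z)V+\sum_i\psi_i .
\end{equation}
Each $\psi_i$ lives on a radial \emph{strip} of width $\asymp e^{h-r}$, which we lift to $\HH$. The function $G_\HH\psi_i=\chi\chi_iW$ is supported in the same strip. Since $|\nabla^j\chi_i|\le C_je^{r-h}$ for $j\ge1$, interior estimates for $W$ give
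\begin{equation}\label{envelope}
|\nabla^j\psi_i|\le C_jAe^{-3(h-r)/2}\quad(j\ge0),\qquad\int_{h\ge r+t}|\psi_i|\le CAe^{-t/2}.
\end{equation}

\subsection{The loop equation}

\begin{thm}\label{loop}
For each $c\in(0,c_2/2]$ there is $c'\in(0,c/2]$ with the following property. Let $z=z_0,z_1,\dots,z_n$ satisfy $|z_i-\frac14|\le g^{-c}$, and let $g^{-1/3}\le\Psi\le g^{-c}$. Assume that w.o.p.
\[
\Lambda\le g^{-c}\quad\text{and}\quad|w|+D+\Theta\le\Psi\quad\text{at each }z_i .
\]
Let $F$ be a polynomial in $m(z_1),\dots,m(z_n)$ of bounded degree, with coefficients at most $g^C$. Write $G_i=(\Delta-z_i)^{-1}$. Then, up to a negligible error,
\[
\bigg|\EE1_\cG\Big[\Big(w^2-\nu w+\frac{\Tr G^2}{N^2}\Big)F+\frac2{N^3}\sum_{i=1}^n\Tr(GG_i^2)\,\partial_iF\Big]\bigg|\le g^{-c'}\Psi^2\,\EE1_\cG F^* ,
\]
where $F^*$ is the supremum of $|F|+\Psi|\nabla F|+\Psi^2|\nabla^2F|$ on the polydisc of radius $\Psi^{3/2}$ about $(m(z_i))_i$.
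\end{thm}

\begin{proof}
All integrands below are bounded by a power of $g$ on $\cG$. So inside expectations we may assume that $X$ is good and satisfies the hypotheses. We write $\approx$ for equality up to $\tO(g^{-c/2}\Psi^2F^*)$ and negligible terms. Note that $g^{-0.8}\le g^{-c/2}\Psi^2$.

\emph{Step 1: invariance.} Let $\psi_\pm$ be the model pair. Put $\psi=\psi_-$, and let $\psi'$ be the translate of $\psi_+$ by $\fl_T$. Twist an $R$-wide $(\alpha,p)$ so that the right copy of $p\fl_T$ is glued to the left copy of $p$. By Lemma \ref{twist},
\begin{equation}\label{inv}
\EE1_\cG\int_{\rm wide}F(X)\,\Phi_p(\psi_-,\psi_+)\,d\mu_X=\EE1_\cG\int_{\rm wide}F(X')\,\Phi'_{p'}(\psi_-,\psi_+)\,d\mu_X .
\end{equation}
By Lemmas \ref{equi}(1) and \ref{avoid}(1) and by \eqref{mean}, the inner integral on the left is $\approx\varkappa wF$.

\emph{Step 2: expansion.} Let $\int^*$ denote integration against $\cT_\HH(q,q')\,dq\,dq'$, at the parameter $z$, over $|\sigma(q)|\le\ell_\alpha/2$ and $|\sigma(q')-\sigma(q)|\le2T$. Let $K_i^2$ be the kernel of the square of $K$ at $z_i$, and put
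\[
Q=\int^*\Phi_p(\psi,q)\Phi_p(q',\psi'),\qquad Q_i=\frac1N\int^*K_i^2(\pi_pq,\pi_pq').
\]
Then $|Q_i|\lesssim\Psi^2$ pointwise. By Lemma \ref{equi}(1), the quantities $\Phi_p(\psi,\psi')$, $\Phi_p(\psi,q)$ and $\Phi_p(q',\psi')$ have $L^2(\mu_X)$ norms $\lesssim\Psi$.

The functions $K_\HH\psi$ and $K_\HH\psi'$ are negligible on the strip. So Lemma \ref{tmatrix}(1), \eqref{Tdecay} and Lemma \ref{avoid}(1) give
\[
\Phi'_{p'}(\psi_-,\psi_+)=\Phi_p(\psi,\psi')-Q+e,\qquad\int_{\rm wide}|e|\,d\mu_X\lesssim g^{-c}\Psi^2+g^{-0.9}.
\]
Next integrate Lemma \ref{tmatrix}(1) over the diagonal of $X\setminus U^+$. The set $U^+$ contributes $\tO(1/N)$ to $m$, to $m(z_i)$ on $X'$, and to $Q_i$. Replacing $z_i$ by $z$ in $\cT_\HH$ costs $\tO(g^{-c/2})$, by analyticity. Hence
\[
m^{X'}(z_i)-m^X(z_i)=-Q_i+\tO(g^{-c/2}\Psi^2).
\]
Now Taylor expand $F(X')$, and remove the restriction to wide $\alpha$ by Lemma \ref{avoid}(1). The inner integral on the right of \eqref{inv} is
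\begin{equation}\label{expand}
\approx F\int\big(\Phi_p(\psi,\psi')-Q\big)\,d\mu_X-\sum_i\partial_iF\int\Phi_p(\psi,\psi')\,Q_i\,d\mu_X .
\end{equation}

\emph{Step 3: averaging.} Take $x$ in the support of $\psi$ and $x'$ in the support of $\psi'$. The integrands are tame functions of the frames at times $0$, $T$, $\sigma(q)$ and $\sigma(q')$. A gap of length $T/3$ between $0$ and $T$ splits these times into two groups. By Lemma \ref{equi}, we may give the groups independent Liouville frames $v$ and $v'$. Across the gap, $K_\HH$ and $\varphi$ are negligible.

For kernels $f_1(\Delta)$ and $f_2(\Delta)$, the eigenfunction expansion gives
\begin{equation}\label{pair}
\mathbb E_{v,v'}\big[f_1(\pi_vx_1,\pi_{v'}y_1)f_2(\pi_vx_2,\pi_{v'}y_2)\big]=\frac1{N^2}\sum_jf_1(\lambda_j)f_2(\lambda_j)\varphi_{\lambda_j}(x_1,x_2)\varphi_{\lambda_j}(y_1,y_2).
\end{equation}
We claim that, for every position of $q$ and $q'$,
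\begin{equation}\label{cov1}
\av{\Phi(x,q)\Phi(q',x')}=w^2\varphi(x,q)\varphi(q',x')+\frac{\Tr G^2}{N^2}\varphi(x,q')\varphi(q,x')+\tO(g^{-c/2}\Psi^2).
\end{equation}
There are three cases.
\begin{itemize}
\item If $q$ is grouped with $x$ and $q'$ with $x'$, the second term is negligible, and we use \eqref{mean} twice.
\item If $q$ is grouped with $x'$ and $q'$ with $x$, the first term is negligible, and we use \eqref{pair}. Replacing $\hat\omega(\lambda_j)^2\varphi_{\lambda_j}\varphi_{\lambda_j}$ by $\varphi\varphi$ costs $\tO(\min(1,|\lambda_j-z|))$ in the numerator. Split the sum at $|\lambda_j-z|=g^{-1/10}$. By \eqref{ward}, and since $\sum_j(1+\lambda_j)^{-2}\lesssim N$, the total cost is $\lesssim g^{-1/10}\Psi^2+g^{-0.8}$.
\item If $q$ and $q'$ are in one group, both terms are negligible. Averaging over the other frame produces a factor $\frac1N\int_XK=O(1/N)$.
\end{itemize}
The argument of the last case also gives $\int\Phi_p(\psi,\psi')\,d\mu_X=O(1/N)$. The arguments of the last two cases give
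\begin{equation}\label{cov2}
\frac1N\av{\Phi(x,x')K_i^2(q,q')}=\frac{\Tr(GG_i^2)}{N^3}\big(\varphi(x,q)\varphi(q',x')+\varphi(x,q')\varphi(q,x')\big)+\tO(g^{-c/2}\Psi^3).
\end{equation}
Here the replacement of $\lambda_j$ by $z$ costs $\tO(\Psi^2/N+|z-z_i|\Psi^3)$, since $N^{-3}\|G\|_{\rm HS}\|G_i\|_{\rm HS}^2\lesssim\Psi^3$.

Put $\tau=\iint\varphi(\psi,q)\cT_\HH(q,q')\varphi(q',\psi')$. Insert \eqref{cov1} and \eqref{cov2} in \eqref{expand} and use the symmetry of $\cT_\HH$. Then \eqref{inv} becomes
\begin{equation}\label{almost}
\EE1_\cG\,\varkappa wF\approx-\tau\,\EE1_\cG\Big[\Big(w^2+\frac{\Tr G^2}{N^2}\Big)F+\frac2{N^3}\sum_i\Tr(GG_i^2)\,\partial_iF\Big].
\end{equation}

\emph{Step 4: the constant.} The identity of Lemma \ref{tmatrix}(1) holds on $\HH$ with the kernel $\cT_\HH$. By \eqref{Tdecay}, it continues analytically from $u$ to $-u$. There the free kernel is $K_\HH+\nu\varphi$, by \eqref{jump}. Apply the identity to our two sources, which are adjacent after the twist and far apart before it. All terms involving $K_\HH$ are negligible, and so is $\varphi(\psi,\psi')$. What remains is $\nu\varkappa=-\nu^2\tilde\tau$, up to a negligible error, where $\tilde\tau$ is $\tau$ with $\cT_\HH$ taken at $-u$. Thus
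\[
\tau=-\varkappa/\nu+\tO(g^{-c/2}).
\]
By \eqref{kappa}, $|\varkappa/\nu|\asymp1$. Substitute in \eqref{almost} and divide by $\varkappa/\nu$. This proves the theorem with $c'=c/3$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We use the following two estimates, which are proved in Section \ref{sec:resample}. Each is an implication that holds w.o.p.\ for all $z$ simultaneously.

\begin{prop}\label{meansq}
Fix $c\in(0,c_2/2]$. W.o.p., if $\Lambda\le g^{-c}$ then
\[
D\lesssim|w|+\Theta+g^{-2/5},\qquad|uw|\lesssim\Theta+g^{-c/4}D+g^{-2/5}.
\]
\end{prop}

\begin{prop}\label{supnorm}
Fix $c>0$. W.o.p., if $\Lambda+D+\Theta\le g^{-c}$ then:
\begin{enumerate}
\item $\Theta\lesssim\bar\Theta+N^{-1/2}$;
\item if moreover $D+\Theta\le g^{-1/10}$, then $\Lambda\lesssim g^{-c_2/2}$.
\end{enumerate}
\end{prop}

\subsection{Moment bounds}

Put $w_*=\min(|w|,|w-\nu|)$, and let $\|\cdot\|_{2k}$ be the $L^{2k}$ norm for $\PP$ restricted to $\cG$. For $\im z>0$ and small $u$,
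\begin{equation}\label{Imm}
\im m\le C(|\im u|+w_*).
\end{equation}

\begin{lem}\label{moments}
Let $c,c'$ be as in Theorem \ref{loop} and put $c''=c'/12$. Let $z=E+i\eta$ with $E\le\frac14$ and $\eta\ge g^{-2/3}$. Suppose the hypotheses of that theorem hold at $z$ with $\Psi\le g^{c''}\sqrt\eta$. Then for each $k\ge2$,
\[
\|w_*\|_{2k}\le C_k\sqrt\eta\,\Big((\sqrt\eta/|u|)^{1/2}+g^{-c''}\Big).
\]
\end{lem}

\begin{proof}
Put $\vartheta=1/(N\eta)$. Then $\vartheta\le\sqrt\eta\le|u|$ and $|\im u|\le\sqrt\eta$. Let $P=w(w-\nu)$, so that $|P|\asymp w_*(w_*+|u|)$.

Apply Theorem \ref{loop} with $z_1=z$, $z_2=\bar z$ and $F=P^{k-1}\bar P^k$. We have $N^{-2}|\Tr G^2|\le\vartheta\im m$ and $N^{-3}|\Tr(GG_i^2)|\le\vartheta^2\im m$. With $\Pi=\Psi(|u|+\Psi)$, we obtain
\begin{align*}
\EE1_\cG|P|^{2k}\le{}&C_k\,\EE1_\cG\Big[\vartheta\im m\,|P|^{2k-1}+\vartheta^2\im m\,(w_*+|u|)\,|P|^{2k-2}\Big]\\
&+C_k\sum_{j=1}^3(g^{-c'/3}\Pi)^j\,\EE1_\cG\big(|P|+g^{-c'}\Pi\big)^{2k-j}.
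\end{align*}
Let $y=\|w_*\|_{2k}$. Young's inequality, \eqref{Imm} and the Cauchy--Schwarz inequality give
\[
y(y+|u|)\le C\|P\|_{2k}\le C_k\vartheta\sqrt{(\sqrt\eta+y)(|u|+y)}+C_kg^{-c''}\sqrt\eta\,|u| .
\]
This first gives $y\le C_k\sqrt\eta$. Substituting that bound on the right proves the lemma.
\end{proof}

\subsection{The local law}\label{sec:apriori}

By \cite[Theorem 1.1]{HMT}, we can fix $c_1\in(0,c_2/10]$ such that
\begin{equation}\label{HMTbound}
\PP[\lambda_1\ge\tfrac14-g^{-c_1/2}]\to1 .
\end{equation}
Put $\eta_1=g^{-c_1}$ and $J=[\frac14-\sqrt{\eta_1},\frac14]$.

\begin{lem}\label{shift}
Let $X$ be good, and let $z,\tilde z$ be near $\frac14$, with $\eta=\im z>0$. Suppose $|z-\tilde z|\le A\eta$ and $|\lambda-\tilde z|\ge|\lambda-z|/A$ for all real $\lambda$, where $A\ge1$. If $\Lambda\le1$ and $\Theta^2\lesssim1/(N\sqrt\eta)$ at $z$, then on passing to $\tilde z$ each of $\Lambda$, $D$, $w$ changes by $\lesssim A^2\sqrt\eta$, and $\Theta(\tilde z)\lesssim A\Theta(z)$.
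\end{lem}

\begin{proof}
Expand the resolvent identity in eigenfunctions and use the Cauchy--Schwarz inequality. Both $m$ and $K(x,y)$ change by $\lesssim A^2\eta N\Theta^2\lesssim A^2\sqrt\eta$. The free quantities $m_\HH$ and $K_\HH$ change by at most $C|u-\tilde u|\le C\sqrt{A\eta}$. For $\Lambda$ we also use \eqref{short}. The bound on $\Theta$ follows from the eigenfunction expansion.
\end{proof}

\begin{prop}\label{locallaw}
W.o.p., for all $z=E+ig^{-2/3}$ with $E\in J$,
\[
\Lambda\le g^{-c_1/3},\qquad|w|+D+\Theta\lesssim g^{-1/3}.
\]
\end{prop}

\begin{proof}
We first consider $\eta\ge\eta_1$, where $|u|\ge g^{-c_1/2}$. Suppose $\Lambda\le g^{-c_2/4}$. Then $\Theta\le g^{-2/5}$ by Lemma \ref{basic}. The two bounds of Proposition \ref{meansq} combine to give $D+|w|\le g^{-1/3}$. Proposition \ref{supnorm}(2) then improves the assumption to $\Lambda\lesssim g^{-c_2/2}$.

When $\re s=1+\ell^{-1}$, the series $K=\sum_\gamma K_\HH$ converges absolutely. There \eqref{short} and \eqref{count} give $\Lambda\lesssim e^{-\rho_0}+e^{-c_0R/2}\lesssim g^{-c_2}$. Each $z\in J+i\eta_1$ is reached from this line by decreasing $\re u$ with $\im u$ fixed, and $\eta\ge\eta_1$ along the way. By continuity, the improved bounds hold on $J+i\eta_1$.

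Let $c=c_1/4$, take $c''$ from Lemma \ref{moments}, and fix $\ep>0$ with $3\ep<\min(c'',c_1/4)$. Consider the statement that w.o.p., for all $z\in J+i\eta$,
\begin{equation}\label{induct}
\Lambda\lesssim g^{2\ep}\sqrt{\eta_1},\qquad|w|+D\lesssim\sqrt\eta,\qquad\Theta^2\lesssim1/(N\sqrt\eta).
\end{equation}
It holds for $\eta=\eta_1$, the last bound coming from Proposition \ref{supnorm}(1) and \eqref{ward}. We show that it passes from $\eta$ to $\tilde\eta=\max(g^{-\ep}\eta,g^{-2/3})$. A bounded number of such steps proves the proposition.

By Lemma \ref{shift}, the bound on $\Lambda$ persists on $J+i\tilde\eta$. By the same lemma, the hypotheses of Lemma \ref{moments} hold there with $\Psi=g^{3\ep}\sqrt{\tilde\eta}$. Markov's inequality then gives w.o.p.\ $w_*\le y_0$ on all of $J+i\tilde\eta$, for some $y_0\lesssim\sqrt{\tilde\eta}$.

Where $|u|\le Cy_0$, this gives $|w|\lesssim\sqrt{\tilde\eta}$. The other points form an interval containing the left end of $J$. On it the alternatives $|w|\le y_0$ and $|w-\nu|\le y_0$ are exclusive. At the left end $|w|\le\Psi=o(|\nu|)$, so by continuity the first alternative holds throughout. Hence $|w|\lesssim\sqrt{\tilde\eta}$ everywhere. The bound on $\Theta$ follows from Proposition \ref{supnorm}(1) and \eqref{ward}, and the bound on $D$ from Proposition \ref{meansq}.
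\end{proof}

\subsection{Proof of Theorem \ref{main}}

We quote \cite[Theorem 1.12]{BH} in the case $\beta=1$, with a slightly stronger hypothesis on the error.

\begin{thm}[Bourgade--Huang]\label{BHthm}
Let $S_g$ be random Nevanlinna functions whose representing measures are locally finite sums of unit point masses, with $S_g(\bar\zeta)=\overline{S_g(\zeta)}$. Let $\Omega_g$ be events of probability tending to $1$ such that $S_g(\zeta)1_{\Omega_g}$ has all moments. Suppose that for each $n\ge0$, uniformly for $\zeta,\zeta_1,\dots,\zeta_n$ in compact subsets of $\mathbb C\setminus\mathbb R$,
\[
\mathbb E1_{\Omega_g}\Big[\big(S_g(\zeta)^2+S_g'(\zeta)-\zeta\big)\prod_iS_g(\zeta_i)+2\sum_i\partial_{\zeta_i}\frac{S_g(\zeta)-S_g(\zeta_i)}{\zeta-\zeta_i}\prod_{j\ne i}S_g(\zeta_j)\Big]\to0 .
\]
Then the representing measures converge in distribution, for the vague topology, to the $\mathrm{Airy}_1$ point process.
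\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\mathsf c=(\pi N/4)^{2/3}=(\pi^2(g-1))^{2/3}$, $\Omega_g=\cG$ and
\[
S_g(\zeta)=-\frac N{\mathsf c}\Big(m\big(\tfrac14-\zeta/\mathsf c\big)-m_\HH(\tfrac14)\Big).
\]
This is a Nevanlinna function with unit masses at $\mathsf c(\frac14-\lambda_j)$, $j\ge0$, and $S_g(\zeta)$ is bounded on $\cG$ for each $g$. Let $z_i=\frac14-\zeta_i/\mathsf c$, with $\zeta_0=\zeta$. Apply Proposition \ref{locallaw} at $\frac14+ig^{-2/3}$, and then Lemma \ref{shift} with bounded $A$. Together with complex conjugation, this shows that the hypotheses of Theorem \ref{loop} hold with $c=c_1/4$ and $\Psi=g^{-1/3+\ep}$, for any small $\ep>0$.

By \eqref{jump}, $\frac N{\mathsf c}w=\sqrt\zeta-S_g(\zeta)+O(g^{-1/3})$ and $\frac N{\mathsf c}\nu=2\sqrt\zeta+O(g^{-1/3})$. So w.o.p.
\[
\frac{N^2}{\mathsf c^2}(w^2-\nu w)=S_g(\zeta)^2-\zeta+\tO(g^{-1/3}).
\]
Also
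\[
S_g'(\zeta)=\frac{\Tr G^2}{\mathsf c^2},\qquad\partial_{\zeta_i}\frac{S_g(\zeta)-S_g(\zeta_i)}{\zeta-\zeta_i}=-\frac{\Tr(GG_i^2)}{\mathsf c^3}.
\]
Apply Theorem \ref{loop} to $F=\prod_iS_g(\zeta_i)$ and multiply by $N^2/\mathsf c^2$. This gives the hypothesis of Theorem \ref{BHthm}, with error $O(g^{-c'+(n+3)\ep})$. Hence the points $\mathsf c(\frac14-\lambda_j)$ converge vaguely to the $\mathrm{Airy}_1$ process. The point with $j=0$ tends to infinity and can be dropped.

It remains to show that the point with $j=1$ does not escape to $+\infty$. Let $\eta=g^{-2/3}$ and $E=\frac14-l\eta\in J$, with $l\ge1$ an integer. At $z=E+i\eta$ we have $|u|\asymp\sqrt{l\eta}$ and $|\im u|\le C\sqrt{\eta/l}$. Proposition \ref{locallaw}, Lemma \ref{moments} and \eqref{Imm} give
\[
\|\im m(z)\|_{2k}\le C_k\sqrt\eta\,(l^{-1/4}+g^{-c''}).
\]
An eigenvalue within $\eta$ of $E$ forces $\im m(z)\ge1/(2N\eta)\ge\sqrt\eta/C$. On $\cG$ this has probability at most $C_k(l^{-k/2}+g^{-2kc''})$. Take $k$ large, sum over $l\ge A$, and use \eqref{HMTbound}. We obtain
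\[
\limsup_{g\to\infty}\PP[\lambda_1<\tfrac14-Ag^{-2/3}]\le C/A .
\]
Together with vague convergence, this gives joint convergence of the $k$ largest points.
\end{proof}

\section{Resampling estimates}\label{sec:resample}

We fix $z$ throughout, and pass to all $z$ by a net at the end. The proofs twist along $k$ geodesics at once, with the right copy of $p_i$ becoming $p_i'\fl_T$. The integer $k$ is fixed but arbitrary, and \eqref{compare} gains a power of $g$ proportional to $k$.

\subsection{Proof of Proposition \ref{meansq}}

Put $\Psi=\Theta+g^{-c/4}D+g^{-2/5}$.

\begin{lem}\label{offdiag}
Let $\psi_-$ be a left source and $\psi_+$ a right source. W.o.p., uniformly in the sources, $\Lambda\le g^{-c}$ implies $\av{|\Phi_v(\psi_-,\psi_+)|^2}^{1/2}\lesssim\Psi$.
\end{lem}

\begin{proof}
Write $O(p)=\Phi_p(\psi_-,\psi_+)$ and fix a small $\ep>0$. Suppose that $X$ is good, $\Lambda\le g^{-c}$ and $\av{|O|^2}\ge g^{2\ep}\Psi^2$. By Lemma \ref{basic}, the frames with $|O|>g^{-3c/4}$ contribute $\lesssim g^{-0.9}$ to this mean. By Lemma \ref{equi}(1), the same statements hold for $\mu_X$. So there is a dyadic $\tau\in[g^{-1},g^{-3c/4}]$ such that $\cB=\{|O|\ge\tau\}$ satisfies
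\[
\mu_X(\cB)\ge g^\ep\Psi^2/\tau^2 .
\]
There are $O(L^2)$ possibilities for $\tau$ and for the dyadic size of $\Psi$, so we may fix both.

Sample $(\alpha_i,p_i)_{i\le k}$ independently from $\mu_X$ conditioned on $\cB$. Let $\psi_\pm^i$ be the sources placed at $p_i$. We claim that, with probability $1-o(1)$:
\begin{enumerate}
\item[(a)] the tuple is $R$-wide;
\item[(b)] the screened mass of each $\psi^i_\pm$ is at most $g^{-\ep/4}\tau$;
\item[(c)] $\|K\psi^i_\pm\|_{L^1(U)}\le g^{c/4}\tau$ for each $i$.
\end{enumerate}
These reduce to conditions on one or two indices. For two indices $i\ne j$, fix $p_i$ and vary $p_j$. It suffices to show that each failure has $\mu_X$-measure $\lesssim\Psi^2/\tau^2$, since this is $o(\mu_X(\cB))$. For (a) and (b) this follows from Lemma \ref{avoid}(1) and Markov's inequality. For (c), the mean square of the integral over the collar of $\alpha_i$ is $\lesssim D^2$, because $K_\HH\psi_\pm$ is negligible on the strip. The mean square of the integral over the collar of $\alpha_j$ is $\lesssim\Theta^2$. Chebyshev's inequality proves the claim.

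For such a tuple, Lemma \ref{tmatrix}(1) shows that the twist changes $K(\psi_-^i,\psi_+^i)$ by $\lesssim g^{c/2}\tau^2+g^{-\ep/4}\tau$, which is less than $\tau/3$. So $X'$ is regular, $\Theta'\lesssim\Psi$, and
\[
|\Phi'_{p_i'}(\psi_-,\fl_T\psi_+)|\ge\tau/2\qquad\text{for every }i .
\]
On such an $X'$, by Lemma \ref{equi} and Chebyshev's inequality, each of these $k$ conditions has measure $\lesssim\Psi^2/\tau^2$. By \eqref{compare}, the event we started from has probability $\lesssim g^{-k\ep}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{meansq}]
Apply Lemma \ref{offdiag} to the model pair. By \eqref{mean} and \eqref{kappa}, $|uw|\lesssim\Psi$, which is the second claim.

Let $D(d)=\av{|\Phi_v(x,y)|^2}^{1/2}$, where $d=d(x,y)$. We show that w.o.p.
\begin{equation}\label{Dgoal}
D(d)\le\tO(|w|+\Psi)+D/2 .
\end{equation}
Taking the supremum over $d$ and absorbing $D$ gives the first claim. By \eqref{far} we may assume $d\le T_0$, and by Lipschitz continuity that $d$ lies in a net of polynomial size. So Lemma \ref{offdiag} is needed only for polynomially many pairs of sources. Note that $\Phi_v(\psi,\psi')$ has $L^2(M)$ norm at most $\|\psi\|_1\|\psi'\|_1D$. This norm is unchanged when both measures are moved by an element of $\mathrm{PSL}_2(\mathbb R)$. Put $r_0=L^{1/2}$.

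\emph{The case $d\ge10r_0$.} Take the perpendicular bisector of $[x,y]$ as the axis, with $o$ the midpoint and $x$ on the left. Use \eqref{decomp} in polar coordinates about $x$, with $r=r_0$. Only $O(1)$ strips come within distance $5$ of the right half-plane, and the corresponding $\psi_i$ have total mass $O(e^{-r_0/2})$. Subtracting them from $\delta_x$ leaves a left source. Do the same at $y$. Lemma \ref{offdiag} gives $D(d)\le\tO(\Psi)+Ce^{-r_0/2}D$.

\emph{The case $d<10r_0$.} Use \eqref{decomp} for both $\delta_x$ and $\delta_y$, in polar coordinates about $x$, with $r=L^{2/3}$. This gives pieces $\psi_i$ and $\psi_j'$, indexed cyclically by $\asymp e^r$ strips. Each has mass at most $Ce^{5r_0-r/2}$. For compactly supported $V$,
\[
\Phi_v((\Delta-z)V,q)=\sum_{\gamma\ne1}(\omega V)(\gamma q).
\]
So the terms involving the compactly supported parts vanish unless there is a loop of length $O(r)$ at $\pi_vx$. By \eqref{loops}, their $L^2(M)$ norm is $\lesssim N^{-1/2}$.

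If $|i-j|>C$, a geodesic through $x$ separates the two strips and has distance at least $5$ from each. By Lemma \ref{offdiag}, these pairs contribute $\lesssim\Psi$ in total, since $e^{O(r)}=g^{o(1)}$.

There remains $\sum_i\xi_i$, where $\xi_i(v)=\Phi_v(\psi_i,\sum_{|j-i|\le C}\psi_j')$. Cut the pieces off smoothly at $h=r+30r_0$. By \eqref{envelope}, this costs $Ce^{-5r_0}D$. By \eqref{mean}, the sum then has mean $\lesssim|w|+1/N$. Write $\xi_i(v)=\xi_i^0(vh_i)$, where $h_i$ is a frame at the foot of the $i$th strip. Derivatives of $\xi_i^0$ fall on the sources, so $\|\xi_i^0\|_{H^3}\le e^{Cr_0-r}D$ by \eqref{envelope}. Since $d(h_io,h_jo)\ge2\log|i-j|-C$ for $i\ne j$, \eqref{mix} bounds the variance of the sum by
\[
e^{Cr_0-2r}D^2\sum_{i,j}(1+|i-j|)^{-2c_0}=o(D^2).
\]
This proves \eqref{Dgoal}.
\end{proof}

\subsection{Proof of Proposition \ref{supnorm}}

We decompose a point source into strips and show that only a few of them contribute much.

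\emph{Step 1: set-up.} For part (2), take $\rho=\rho_0$, fix $y\in X$, and put $[\psi]=|K\psi(y)|$. For part (1), fix $\ep>0$ and suppose for contradiction that $\Theta\ge g^\ep(\bar\Theta+N^{-1/2})$. Take $\rho=\ep'L$, with $\ep'>0$ small in terms of $\ep$ and $c$. Put $[\psi]=\|K\psi\|_2/(\sqrt N\Theta_0)$, where $\Theta_0\in[\Theta,2\Theta)$ is a power of $2$. In both cases $[\psi]\lesssim\|\psi\|_1$. Let $[\cdot]'$ be the same seminorm on a twisted surface, with the same $y$ or $\Theta_0$.

Put $r_1=B\rho$ and $r_2=B^3\rho$. By Lemmas \ref{twist} and \ref{tmatrix}(2), any twist along a $\rho$-wide tuple gives a regular $X'$ with $\sup|K'|\lesssim1$ and
\begin{equation}\label{small}
D'+\Theta'+\frac1N\int_{X'}[\delta_q]'\,dq\le e^{-100r_2}.
\end{equation}
In part (2) this holds because $100r_2\le L/B^2$. In part (1) it holds by the choice of $\ep'$, since the last term is at most $\bar\Theta'/\Theta_0\lesssim g^{-\ep}+g^{-c}$.

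\emph{Step 2: strips around a point.} Let $x\in X$. If the ball of radius $10Br_1$ about $x$ is embedded, take $Y=\HH$ centred at $x$, and $r=r_1$. Otherwise $x$ lies within $11Br_1$ of a primitive closed geodesic of length at most $20Br_1$. In that case let $Y$ be its cylinder cover, and take $r=r_2$. In both cases $h(x)\le r/2$. By the definition of $\cG$, the region $\{h\le10Br\}$ embeds in $X$.

We have $|G_Y(x,\cdot)|\lesssim e^{-r/4}e^{-(h-r)/2}$ for $h\ge r-2$. So \eqref{decomp} reads
\begin{equation}\label{atoms}
\delta_x=(\Delta-z)V+A\sum_ib_i,\qquad A\lesssim e^{-r/4},
\end{equation}
with at most $e^{2r}$ terms, each satisfying $|b_i|\le e^{-3(h-r)/2}$. Call $i$ \emph{bad} if $[b_i]\ge e^{-3r}$. We claim that w.o.p., for every $x$ and $y$, at most $e^{2\rho}$ indices are bad.

Suppose not. Let $\cB_i$ be the flow box about the frame tangent to $\{h=r-10\}$ below the $i$th strip, with the strip on its right. Seen from any frame of $\cB_i$, the strip lies at distance at least $5$ to the right of the axis. Discard the $O(1)$ indices for which a geodesic of $Y$ through $\cB_i$ passes within distance $3$ of $y$. From the remaining bad indices, choose $k$ whose boxes are $3\rho$-separated, and label them $1,\dots,k$. Truncate these $b_i$ at $h=11r$. By \eqref{envelope}, this removes mass $O(e^{-5r})$.

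\emph{Step 3: choosing the geodesics.} Sample $(\alpha_i,p_i)$ independently from $\mu_X$ conditioned on $\cB_i$. For $|t|\le Br$, the arcs $p_i\fl_t$ lie in the embedded region. There they follow geodesics of $Y$ which avoid $\{h\le r-11\}$ and bound half-planes more than $2\rho$ apart. We now use Lemma \ref{avoid}(2) and $c_0B\ge100$. With probability $1-o(1)$, the following hold.
\begin{itemize}
\item For $|t|\ge Br$, the point $p_i\fl_t$ stays at distance more than $2\rho$ from $y$, from $\{h\le12r\}$, from the other $\alpha_j$, and from the base points of loops of length at most $2r$. Indeed, by \eqref{loops} these sets are covered by $e^{13r}$ unit balls.
\item No two points of $\alpha_i$ at time lag at least $r$ are within $2\rho$ of each other. Here we parametrise so that the two points and $p_i$ lie in a time interval of length $3\ell/4$.
\end{itemize}
A nontrivial self-approach at lag less than $r$ would give a loop of length at most $2r$, which is excluded. So the tuple is $\rho$-wide. The truncated $b_i$ are unscreened and $y\notin U^+$. Each $p_i$ is joined to $x$, from the left, by a path of length at most $4r$ that crosses no $\alpha_j$. These tuples have measure at least $m_1=(CN)^{-k}$.

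\emph{Step 4: counting on $X'$.} After the twist, all $p_i'$ lie within $4r$ of $x$, while $b_i$ is attached to the frame $p_i'\fl_T$. In that frame, $|b_i|\le\mathfrak e$, where $\mathfrak e(q)=Ce^{-3d(o,q)/2}$ on $B(o,11r)$ and $\mathfrak e=0$ elsewhere. Note that $\int\mathfrak e\le C$. Write $\pi_i=\pi_{p_i'\fl_T}$. Let $U_j$ be the collar of width $2$ about $\alpha_j$, and $\tilde U_i$ its fundamental domain $|\sigma|\le\ell_{\alpha_i}/2$ in the cover $\pi_i$. Define
\begin{align*}
Z_{i0}&=\int\mathfrak e(q)\,[\delta_{\pi_iq}]'\,dq,\qquad
Z_{ii}=\int\mathfrak e(q)\int_{\tilde U_i}|\Phi'_{p_i'\fl_T}(q,q')|\,dq'\,dq,\\
Z_{ij}&=\int\mathfrak e(q)\int_{U_j}|K'(\pi_iq,q')|\,dq'\,dq\qquad(1\le j\le k,\ j\ne i).
\end{align*}
Since $K_\HH b_i=O(e^{-5r})$ on $\tilde U_i$, Lemma \ref{tmatrix}(3) gives $[b_i]\lesssim e^{-5r}+\sum_{j=0}^kZ_{ij}$. As $i$ is bad, $Z_{ij(i)}\ge e^{-4r}$ for some $j(i)$.

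We bound the measure of such tuples on a fixed regular $X'$ satisfying \eqref{small}. We may move $x$ and $y$ to $g^{-1}$-nets of $X'$, at the cost of slightly changing the radius $4r$ and the threshold. There are then at most $g^8$ choices of $x$, $y$, $r$ and $\Theta_0$, and $(k+1)^k$ choices of the function $j(\cdot)$.

Restrict each $p_i'$ to the ball about $x$, which has measure at most $Ce^{4r}/N$. By Lemma \ref{equi}(2), $p_i'\fl_T$ is then still equidistributed. For fixed values of the other frames, the integral of $Z_{ij}$ over $p_i'$ is therefore $\lesssim e^{4r}N^{-1}e^{-100r}$, by \eqref{small}. For $Z_{ii}$ there are three times, those of $p_i'$, $q$ and $q'$. If $q'$ is grouped with $q$, we use $D'$, and otherwise we use $\Theta'$.

The graph with edges $\{i,j(i)\}$, $j(i)\notin\{0,i\}$, is $3$-colourable. So it has an independent set of size at least $k/3$. Integrate first over the frames in this set, using Markov's inequality for each. The fibre has measure at most
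\[
m_2=C_k\,g^8\,(Ce^{4r}/N)^k\,e^{-30rk}.
\]
Since $r\ge\rho$ is a fixed multiple of $L$ and $k$ is arbitrary, \eqref{compare} proves the claim of Step 2.

\emph{Step 5: conclusion.} By \eqref{atoms} and the claim, w.o.p.
\[
[\delta_x-(\Delta-z)V]\lesssim e^{-r/4}(e^{2\rho}+e^{-r})\lesssim e^{-\rho}\qquad\text{for all }x,y .
\]
Moreover $K(\Delta-z)V=\omega V$, which is supported in the embedded region.

In part (1) we have $\|\omega V\|_2\le e^{2r}\le g^{\ep/2}$. Taking the supremum over $x$ gives $\sqrt N\Theta\lesssim g^{\ep/2}+e^{-\rho}\sqrt N\Theta$. This contradicts $\Theta\ge g^\ep N^{-1/2}$.

In part (2), $\omega V(y)=K_Y(x,y)$ if $h(y)\le r-1$, and $|\omega V(y)|\lesssim e^{-r/4}$ otherwise. Every arc of length at most $\rho_0$ from $x$ stays in $\{h\le r-1\}$. The terms of $K_Y=\sum_{\gamma\in\pi_1(Y)}K_\HH$ coming from longer arcs sum to $\lesssim e^{-\rho_0/2}$. Hence $\Lambda\lesssim e^{-\rho_0/2}=g^{-c_2/2}$. \qed

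\end{document}
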